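\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{fthm}{Theorem}[section]
\newtheorem{flemma}{Lemma}[section]
\newtheorem{fprop}{Proposition}[section]
\newtheorem{fcor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{fdefi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{frmk}{Remark}[section]
\newtheorem{fquest}{Question}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Q}{\mathcal{Q}}

\begin{document}

\title[Linear Weingarten Hypersurfaces]{Linear Weingarten Hypersurfaces, the Positivstellensatz, and the Interior Curvature Estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a graph in a Riemannian manifold of dimension $n+1$ whose principal curvatures satisfy $\sigma_d=\sum_{k<d}c_k\sigma_k$, where $2\le d\le n$ and the real constants $c_k$ define a strictly $\Upsilon$-stable polynomial. We determine when the curvature of an admissible solution is bounded in the interior by its $C^1$ norm. Such a bound holds in every Riemannian manifold if $c_{d-1}>0$, or if $c_{d-1}=0$ and $c_{d-2}>0$. For all other coefficients it fails in Euclidean space, even for real analytic solutions. The proof combines a Positivstellensatz on $\Upsilon$-cones with a cone preserving deformation of the solution.
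\end{abstract}
\maketitle

\section{Introduction}

A hypersurface is called \emph{linear Weingarten} when the elementary symmetric functions $\sigma_k$ of its principal curvatures obey a linear relation. In Euclidean space such relations are satisfied by the hypersurfaces parallel to one of constant mean, scalar or Gauss curvature, and by the critical points of linear combinations of quermassintegrals. A basic question of regularity theory is whether the curvature of a solution can be bounded away from the boundary with no information on the boundary values.

Let $\bar g$ be a smooth Riemannian metric on $\R^{n+1}=\{(x,z)\}$; locally every Riemannian manifold has this form. For a smooth function $u$ on $B_R\subset\R^n$, let $\kappa=(\kappa_1,\dots,\kappa_n)$ be the principal curvatures of its graph with respect to the upward normal. We study
\begin{equation}\label{eq:main}
P(\kappa):=\sigma_d(\kappa)-\sum_{k=0}^{d-1}c_k\sigma_k(\kappa)=0,\qquad 2\le d\le n.
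\end{equation}
We say that the \emph{interior curvature estimate} holds if for all $R,\Lambda>0$ there is a constant $C$ such that every smooth admissible solution with $|u|+|Du|\le\Lambda$ on $B_R$ has $|\kappa|\le C$ on $B_{R/2}$. Admissibility is defined below.

For the Gauss curvature of surfaces this estimate goes back to Heinz \cite{He}. The examples of Pogorelov \cite{Po} and Urbas \cite{Ur} show that for $\sigma_k$ with $k\ge3$ something more is needed, and Sheng--Urbas--Wang \cite{SUW} obtained an estimate under affine boundary values. Guan--Zhang \cite{GZ} treated $\sigma_k/\sigma_{k-1}$. The scalar curvature equation was handled by Guan--Qiu \cite{GQ} under a lower bound on $\sigma_3$, by Qiu \cite{Qi} for $n=3$, and by Fan--Shankar \cite{FS} for $n=4$. Then Li--Wu \cite{LW} settled the Hessian equation $\sigma_2(D^2u)=1$ in all dimensions, and their method led to the following.

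\begin{fthm}[Qiu--Yan \cite{QY}]
In Euclidean space, the interior curvature estimate holds for $\sigma_2(\kappa)=1$, $\sigma_1(\kappa)>0$, in every dimension.
\end{fthm}

Han--Ma \cite{HM} extended this to Euclidean curvature quotient equations of order $3\le k<n$. For the special Lagrangian curvature equation there are estimates of Qiu--Zhou \cite{QZ}, counterexamples of Qiu--Tao \cite{QT}, and a compactness theorem of Smith \cite{Sm} for convex solutions in Riemannian manifolds. Liu \cite{Liu} constructed nonclassical solutions of curvature quotient equations. These works concern particular polynomials. To our knowledge, the estimates for nonconvex scalar curvature graphs have been confined to Euclidean space.

A framework for all the equations \eqref{eq:main} comes from complex geometry. In his work on the deformed Hermitian--Yang--Mills equation, Lin \cite{Lin1} attached to $P$ a chain of nested sets, the $\Upsilon$-cones, and compared them through a Positivstellensatz. Following \cite{Lin2}, we call $P$ \emph{$\Upsilon$-stable} if, for $0\le k\le d-1$, the $k$-th derivative of $\hat P(t):=P(t,\dots,t)$ has a largest real root $r_k$, and
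\[
r_0\ge r_1\ge\dots\ge r_{d-1}.
\]
It is \emph{strictly} $\Upsilon$-stable if moreover $r_0>r_1$. Then $\{P=0\}$ has a smooth, convex, elliptic branch, which is its intersection with the cone $\Upsilon_1$ of Section~\ref{sec:pos}. A solution is \emph{admissible} if $\kappa$ lies on this branch.

\begin{fquest}
For which strictly $\Upsilon$-stable $P$, and for which metrics $\bar g$, does the interior curvature estimate hold?
\end{fquest}

We show that the answer is decided by two coefficients.

\begin{fthm}\label{thm:class}
Let $P$ be strictly $\Upsilon$-stable. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Either $c_{d-1}>0$, or $c_{d-1}=0$ and $c_{d-2}>0$.
\item The interior curvature estimate holds for every Riemannian metric $\bar g$.
\item The interior curvature estimate holds for the Euclidean metric.
\end{enumerate}
If \textup{(a)} fails, there are real analytic admissible solutions in Euclidean space, over a fixed ball, that are bounded in $C^1$ and unbounded in the interior in $C^{1,\alpha}$ for every $\alpha>1/3$.
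\end{fthm}

The positive part is a case of a theorem that needs no polynomial structure. Let $\Gamma_d=\{\sigma_1>0,\dots,\sigma_d>0\}$. A \emph{curvature function} on $\Gamma_d$ is a smooth, positive, symmetric, concave function $f$, homogeneous of degree one, with $f_i=\partial f/\partial\kappa_i>0$.

\begin{fthm}[A Priori Estimates]\label{thm:est}
Let $2\le d\le n$, and let $f$ be a curvature function on $\Gamma_d$ such that
\begin{equation}\label{eq:dom}
\sup_{\Gamma_d}\ f^2\,\sigma_{d-2}/\sigma_d<\infty.
\end{equation}
Let $\psi$ be smooth on $\overline{B_R}\times[-\Lambda,\Lambda]$ with $\psi\ge1/\Lambda$ and $\|\psi\|_{C^2}\le\Lambda$. If $u\in C^\infty(B_R)$ satisfies $|u|+|Du|\le\Lambda$ and
\begin{equation}\label{eq:f}
f(\kappa)=\psi(x,u),\qquad\kappa\in\Gamma_d,
\end{equation}
then $\sup_{B_{R/2}}|\kappa|\le C(n,f,\bar g,R,\Lambda)$.
\end{fthm}

\begin{fcor}\label{cor}
In every Riemannian manifold, the interior curvature estimate holds for $\sigma_2=\psi$, $\sigma_d/\sigma_{d-1}=\psi$ and $\sigma_d/\sigma_{d-2}=\psi$, where $\psi=\psi(x,z)>0$ is smooth and $\kappa$ lies in $\Gamma_2$, $\Gamma_d$ and $\Gamma_d$, respectively. For Krylov's equations \cite{Kr}, that is, \eqref{eq:main} with all $c_k\ge0$ and some $c_k>0$, it holds for all metrics if and only if $c_{d-1}+c_{d-2}>0$.
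\end{fcor}

\begin{frmk}
The criterion cannot be read off from the corresponding Hessian equations. The equation $\prod_i(\kappa_i-1)=1$ has the estimate in all dimensions, although $\det(D^2u-I)=1$ has Pogorelov's singular solutions for $n\ge3$. The equation $\sigma_2(\kappa)+\sigma_1(\kappa)=0$ does not have it, although its Hessian counterpart is a translate of the equation in \cite{LW}. Our results concern smooth solutions. The constant in Theorem~\ref{thm:est} comes from a compactness argument and is not explicit.
\end{frmk}

We outline the proof. In \cite{Lin1}, a Positivstellensatz produces inclusions between cones, and a path is then chosen along which the cone condition is preserved. We follow this plan, but move the hypersurface instead of the coefficients. Under (a), the Positivstellensatz places the whole admissible branch inside one model set
\begin{equation}\label{eq:Q}
\Q=\{\kappa\in\Gamma_d:\ \sigma_d(\kappa)\ge\varepsilon\,\sigma_{d-2}(\kappa)\},\qquad\varepsilon>0.
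\end{equation}
We then move the solution by a Hamilton--Jacobi flow that keeps $\kappa$ in $\Q$ outside a small ball and lifts the center more than the boundary. The small ball is filled in with a paraboloid. The distance to the resulting hypersurface gives the cutoff function in a Pogorelov type estimate.

The scheme of first separating the solution from a comparison function and then applying a Pogorelov estimate is due to Li--Wu \cite{LW}; see also Mooney \cite{Mo} and Chou--Wang \cite{CW}. Its two-surface form is due to Qiu--Yan \cite{QY}. Our comparison hypersurface solves no Dirichlet problem and need not satisfy any equation. This is what allows an arbitrary $f$ and an arbitrary metric. Deforming a subsolution into another is in the spirit of Caffarelli's sup-convolutions \cite{Ca}, and our Hamiltonian contains the radial derivative used by Guan--Qiu \cite{GQ}.

The paper is arranged as follows. Section~\ref{sec:pre} contains the basic formulas and the Positivstellensatz. Section~\ref{sec:path} constructs the deformation. Section~\ref{sec:est} proves Theorem~\ref{thm:est}. Section~\ref{sec:ex} constructs the counterexamples and completes the proof of Theorem~\ref{thm:class}.

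\section{Preliminaries}\label{sec:pre}

\subsection{Basic Formulas of Graphs and Curvature Functions}

We write $\one=(1,\dots,1)$, and $(\kappa|j)$ for $\kappa$ with $\kappa_j$ deleted. We put $\sigma_0=1$, and $\sigma_k=0$ if $k<0$ or $k$ exceeds the number of variables. The following facts are standard; see \cite{CNS,CW,GZ}. The set $\Gamma_d$ is an open convex cone. Each $\kappa\in\Gamma_d$ has at least $d$ positive entries, and $(\kappa|j)\in\Gamma_{d-1}$. The functions $(\sigma_d/\sigma_l)^{1/(d-l)}$, $0\le l<d$, are curvature functions on $\Gamma_d$.

For a curvature function $f$ and $\kappa_1\ge\dots\ge\kappa_n$, we set
\[
\nu_i=\frac{f_i}{\sum_jf_j},\qquad m=\sum_i\nu_i\kappa_i,\qquad S=\sum_i\nu_i|\kappa_i|.
\]

\begin{flemma}\label{lem:w}
We have $\nu_1\le\dots\le\nu_n$, $\sum_jf_j\ge f(\one)$, and $0<m\le f(\kappa)/f(\one)$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
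\item $\sum_i\nu_iA_{ii}\ge0$ for every symmetric matrix $A$ with eigenvalues in $\Gamma_d$;
\item $\nu_j\ge c(n)>0$ whenever $\kappa_j\le0$.
\end{enumerate}
\end{flemma}

\begin{proof}
The ordering follows from symmetry and concavity. Concavity and homogeneity give $Df(\kappa)\cdot\mu\ge f(\mu)>0$ for $\mu\in\Gamma_d$, with equality at $\mu=\kappa$. This proves the other first assertions. It also proves (a), because the diagonal of $A$ is a convex combination of permutations of its eigenvalues. In (b) we have $j>d$. For small $c'>0$, the vector whose first $d$ entries are $1$, whose last entry is $-c'$, and whose other entries vanish lies in $\Gamma_d$. Hence $d\nu_j\ge\nu_1+\dots+\nu_d\ge c'\nu_n\ge c'/n$.
\end{proof}

Let $N$ be the upward unit normal of a graph and $\theta=\langle N,\partial_z\rangle>0$. In the coordinates $x$, the second fundamental form is $h=\theta(D^2u+b)$. The induced metric $g$, the matrix $b$, and $\theta$ are smooth functions of $(x,u,Du)$. Thus $\kappa=\kappa(x,z,p,Z)$ is defined for every $2$-jet, with $p$ in place of $Du$ and $Z$ in place of $D^2u$. Let $e_i\in\R^n$ be $g$-orthonormal principal directions and $e^i=ge_i$. A dot denotes the Euclidean product.

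\begin{flemma}
While $(x,z,p)$ stays in a bounded set, $|e_i|$ and $|e^i|$ are comparable to $1$, and
\begin{equation}\label{eq:frame}
\sum_i(v\cdot e_i)(v'\cdot e^i)=v\cdot v',\qquad Ze_i=\theta^{-1}\kappa_ie^i+O(1).
\end{equation}
If $F(\kappa)$ is smooth and symmetric with $F_i\ge0$, its first variation is
\begin{equation}\label{eq:var}
\delta F=\theta\sum_iF_i\,\delta Z(e_i,e_i)+O\Bigl((|\delta x|+|\delta z|+|\delta p|)\sum_iF_i(1+|\kappa_i|)\Bigr).
\end{equation}
\end{flemma}

\begin{proof}
We have $he_i=\kappa_ie^i$ and $\delta F=\sum_iF_i\,(\delta h-\kappa_i\delta g)(e_i,e_i)$, where $\delta h=\theta\,\delta Z+\theta\,\delta b+h\,\delta\theta/\theta$.
\end{proof}

On the graph of a solution of \eqref{eq:f}, let $L=\sum_i\nu_i\nabla_i\nabla_i$, where $\nabla_i$ is the covariant derivative along $e_i$.

\begin{flemma}\label{lem:simons}
Under the hypotheses of Theorem~\ref{thm:est}, we have $\theta_i=O(1+|\kappa_i|)$, $h_{1j1}=h_{11j}+O(1)$, and
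\[
L\theta=-\theta\sum_i\nu_i\kappa_i^2+O(1+S).
\]
At points where $\kappa_1\ge1$,
\[
\sum_i\nu_ih_{11ii}\ge m\kappa_1^2-\kappa_1\sum_i\nu_i\kappa_i^2+2\sum_{\kappa_j<\kappa_1}\frac{\nu_j-\nu_1}{\kappa_1-\kappa_j}\,h_{1j1}^2-C\kappa_1.
\]
\end{flemma}

\begin{proof}
Since $\sigma_1>0$, we have $|\kappa|\le C\kappa_1$. The Codazzi equation gives $h_{ijk}=h_{ikj}+O(1)$, and differentiating \eqref{eq:f} gives $\sum_i\nu_ih_{iik}=O(1)$. The formulas for $\theta$ follow from these and $\bar\nabla_iN=-\kappa_ie_i$. The Ricci and Gauss equations give
\[
h_{11ii}=h_{ii11}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2+O(\kappa_1).
\]
Differentiate \eqref{eq:f} twice along $e_1$, and use $\nabla_1\nabla_1\psi=O(\kappa_1)$. For a symmetric matrix $A$, the second derivative of $f$ in the direction $A$ equals $\sum f_{ij}A_{ii}A_{jj}+\sum_{i\ne j}\frac{f_i-f_j}{\kappa_i-\kappa_j}A_{ij}^2$. The first sum, and each term of the second, is nonpositive by concavity. This gives the inequality.
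\end{proof}

\subsection{$\Upsilon$-cones and the Positivstellensatz}\label{sec:pos}

In this subsection we allow $1\le d\le n$. For $I\subset\{1,\dots,n\}$ let $\partial_I=\prod_{i\in I}\partial_i$. If $G$ is a symmetric multi-affine polynomial in $n$ variables, then $G':=\partial_nG$ is one in $n-1$ variables, and its diagonal restriction is $\frac1n\frac{d}{dt}\hat G$. In particular, if $P$ is $\Upsilon$-stable and $d\ge2$, then $P'$ is $\Upsilon$-stable with roots $r_1\ge\dots\ge r_{d-1}$.

\begin{fdefi}[$\Upsilon$-cones, Lin \cite{Lin1,Lin2}]
For $\Upsilon$-stable $P$, put
\[
\Upsilon_k=\{\lambda\in\R^n:\ \partial_IP(\lambda)>0\text{ whenever }k\le|I|\le d-1\},\qquad\Gamma_P=\Upsilon_0.
\]
\end{fdefi}

Thus $\lambda\in\Upsilon_1$ if and only if $(\lambda|i)\in\Gamma_{P'}$ for all $i$. By Taylor's formula, $\Gamma_P$ is stable under adding vectors with nonnegative entries, and $t\one\in\Gamma_P$ if and only if $t>r_0$. Looking at leading terms, we see that large multiples of any vector of $\Gamma_d$ lie in $\Gamma_P$. The derivatives of order $d-1$ show that $\sigma_1$ is bounded below on $\Gamma_P$. We quote one result.

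\begin{fthm}[Lin \cite{Lin2} for $d=n$; Fang--Ma \cite{FM1}, {\cite[Theorem 8.2]{FM2}} for $d\le n$]\label{thm:cvx}
If $P$ is $\Upsilon$-stable, then $\Gamma_P$ is convex and is a connected component of $\{P>0\}$.
\end{fthm}

If $\mu\in\Gamma_{P'}$, then $P(\mu,t)$ is affine and increasing in $t$, and $(\mu,t)\in\Gamma_P$ for large $t$. Therefore
\begin{equation}\label{eq:line}
\text{for }\mu\in\Gamma_{P'},\qquad(\mu,t)\in\Gamma_P\iff P(\mu,t)>0.
\end{equation}

Parts (a) and (b) below are forms of the Positivstellensatz and $\Upsilon$-dominance theorems of \cite{Lin1,Lin2,FM1}. We include short proofs.

\begin{fthm}[Positivstellensatz]\label{thm:pos}
Let $P$ be $\Upsilon$-stable.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $d\ge2$ and $r_0>r_1$, then $P(\mu,t)=P(\mu,0)<0$ for $\mu\in\partial\Gamma_{P'}$, and $\partial\Gamma_P=\{P=0\}\cap\Upsilon_1$.
\item Let $G$ be symmetric and multi-affine of degree at most $d$. If $\hat G^{(d)}\ge0$ and $\hat G^{(k)}(r_k)\ge0$ for $0\le k\le d-1$, then $G\ge0$ on $\overline{\Gamma_P}$.
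\item If $d\ge2$, $r_{d-1}\ge0$ and $r_{d-2}>0$, then $\overline{\Gamma_P}\subset\Q$ for some $\varepsilon>0$.
\end{enumerate}
\end{fthm}

\begin{proof}
(a) We have $P'(\mu)=0$ and $\hat P(r_1)<0$. The polynomial $\tilde P=P-\hat P(r_1)$ is $\Upsilon$-stable and $\tilde P'=P'$. Suppose $\tilde P(\mu,0)>0$. For any $T$ we can choose $\mu'\in\Gamma_{P'}$ so close to $\mu$ that $\tilde P(\mu',-T)>0$. By \eqref{eq:line}, $(\mu',-T)\in\Gamma_{\tilde P}$. This contradicts the lower bound for $\sigma_1$ on $\Gamma_{\tilde P}$. So $P(\mu,0)\le\hat P(r_1)<0$.

If $\lambda\in\partial\Gamma_P$, then $P(\lambda)=0$ and each $(\lambda|i)$ lies in $\overline{\Gamma_{P'}}$. By what we just proved it is not on the boundary, so $\lambda\in\Upsilon_1$. The converse follows from \eqref{eq:line}.

(b) For $d=1$, $G$ is a nondecreasing affine function of $\sigma_1$ and the claim is clear. Let $d\ge2$. By induction, $G'\ge0$ on $\overline{\Gamma_{P'}}$. Fix $\lambda\in\Gamma_P$. Consider the points of $\Gamma_P\cap[\min\lambda_i,\max\lambda_i]^n$ at which $P=P(\lambda)$ and $G\le G(\lambda)$. They form a nonempty compact set, on which we minimize $\sigma_1$.

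Suppose the minimizer has two different entries $x,y$, and freeze the others, $\mu$. In these two variables we can write
\[
P=A(x-e)(y-e)+P_*,\qquad G=A_*(x-e)(y-e)+B_*(x+y-2e)+G_*,
\]
with $A>0$ and $x,y>e$. Since $P'(\mu,t)=A(t-e)>0$ for $t>e$, we have $(\mu,e)\in\overline{\Gamma_{P'}}$. Hence $B_*=G'(\mu,e)\ge0$. Move along the hyperbola $(x-e)(y-e)=\mathrm{const}$ to its vertex. This keeps $P$ fixed, so we stay in $\Gamma_P$. It does not increase $G$, and it decreases $\sigma_1$, a contradiction.

So the minimizer is $t\one$ with $t>r_0$. Since $\hat G$ is nondecreasing on $[r_1,\infty)$, we get $G(\lambda)\ge\hat G(t)\ge\hat G(r_0)\ge0$.

(c) Apply (b) with $\hat G=t$ and with $\hat G=t^k-r_{d-2}^2t^{k-2}$ for $2\le k\le d$. The hypotheses hold because $r_j\ge r_{d-2}$ for $j\le d-2$ and $r_{d-1}\ge0$. We obtain $\sigma_1\ge0$ and $\sigma_k\ge\varepsilon\sigma_{k-2}$ on $\overline{\Gamma_P}$, for some $\varepsilon>0$. Then $\sigma_1^2\ge2\sigma_2>0$, and all of $\sigma_1,\dots,\sigma_d$ are positive.
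\end{proof}

\begin{flemma}\label{lem:gauge}
If $P$ is strictly $\Upsilon$-stable, $d\ge2$, $r_{d-1}\ge0$ and $r_{d-2}>0$, then $\partial\Gamma_P=\{f=1\}$ for a curvature function $f$ on $\Gamma_d$ satisfying \eqref{eq:dom}.
\end{flemma}

\begin{proof}
Put $f(\kappa)=\sup\{t>0:\kappa/t\in\overline{\Gamma_P}\}$. By Theorem~\ref{thm:pos}(c), $0<f^2\le\sigma_d/(\varepsilon\sigma_{d-2})$ on $\Gamma_d$. The convex set $\overline{\Gamma_P}\subset\Gamma_d$ contains a tail of every ray of $\Gamma_d$, so $\Gamma_d$ lies in its recession cone. By Theorem~\ref{thm:pos}(a), the inner normal $DP$ has positive entries on $\partial\Gamma_P$. It pairs nonnegatively with $\Gamma_d$, hence positively, as $\Gamma_d$ is open. So every ray of $\Gamma_d$ meets $\partial\Gamma_P$ once, transversally. Thus $f$ is smooth and $f_i>0$. It is concave because it is homogeneous and $\{f\ge1\}$ is convex.
\end{proof}

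\subsection{The Model Set $\Q$}

Let $2\le d\le n$ and $\varepsilon>0$. By the Newton--Maclaurin inequalities, $\sigma_1,\dots,\sigma_d$ have positive lower bounds on $\Q$. So $\Q$ is a closed convex subset of $\R^n$ with smooth boundary, contained in $\Gamma_d$. Define
\[
F(\kappa)=\sup\{t:\ \kappa-t\one\in\Q\},\qquad\kappa\in\R^n.
\]
This function is smooth and symmetric. Its gradient is the inner normal of $\Q$ at $\kappa-F(\kappa)\one$, normalized by $\sum_iF_i=1$. We write $t^+=\max\{t,0\}$.

\begin{flemma}\label{lem:Q}
Where $|F|\le1$, we have $F_j\,(1+(\kappa_j^+)^2)\ge c(n,\varepsilon)>0$ for all $j$.
\end{flemma}

\begin{proof}
We may assume $\kappa\in\partial\Q$. If $\kappa_j\le0$, use Lemma~\ref{lem:w}(b). Let $\kappa_j>0$, $s_k=\sigma_k(\kappa|j)$, and $x=s_{d-1}/s_{d-2}>0$. Newton's inequalities give $s_ds_{d-2}\le\vartheta s_{d-1}^2$ and $s_{d-1}s_{d-3}\le\vartheta s_{d-2}^2$ with $\vartheta=\vartheta(n)<1$. Since $\varepsilon=\sigma_d/\sigma_{d-2}$,
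\[
\partial_j(\sigma_d-\varepsilon\sigma_{d-2})=\frac{s_{d-1}s_{d-2}-s_ds_{d-3}}{\sigma_{d-2}}\ge(1-\vartheta^2)\frac{s_{d-1}s_{d-2}}{\sigma_{d-2}}.
\]
The sum of all the partial derivatives is at most $n\sigma_{d-1}=ns_{d-2}(x+\kappa_j)$. Also,
\[
\frac{\sigma_{d-2}}{s_{d-2}}=1+\kappa_j\frac{s_{d-3}}{s_{d-2}}\le\frac{x+\kappa_j}{x},\qquad
\frac{\sigma_{d-2}}{s_{d-2}}=\frac{s_d+\kappa_js_{d-1}}{\varepsilon s_{d-2}}\le\frac{x(x+\kappa_j)}{\varepsilon}.
\]
Therefore $F_j\ge c\max\{x^2,\varepsilon\}/(x+\kappa_j)^2\ge c/(1+\kappa_j^2)$.
\end{proof}

\section{Constraints on the Deformation Path}\label{sec:path}

This section uses no equation, only the condition $\kappa\in\Q$. We construct a deformation of $u$ subject to three constraints.

\begin{fprop}\label{prop:path}
Let $0<r<1/8$. There are positive constants $s_0,a_0,a_1,C$, depending only on $n,\varepsilon,\bar g,\Lambda,r$, with the following property. Let $u\in C^\infty(B_3)$ satisfy $|u|+|Du|\le\Lambda$ and $\kappa\in\Q$, and let $0<s\le s_0$. Then there is a $C$-Lipschitz function $U$ on $\R^n$ with $|U-u|\le Cs$ on $B_2$ that satisfies:
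\begin{description}
\item[Interior constraint] $U-u\ge4a_0s$ on $B_{1/4}$.
\item[Boundary constraint] $U-u\le a_0s$ on $\partial B_1$.
\item[Cone constraint] Suppose $r/2\le|y|\le5/4$ and a smooth function touches $U$ from above at $y$. Then a smooth function $\hat U$ touches $U$ from below at $y$, and
\[
\kappa\bigl(y,z,D\hat U(y),D^2\hat U(y)\bigr)-a_1s\one\in\Q\quad\text{whenever }|z-u(y)|\le a_1s.
\]
\end{description}
\end{fprop}

Cutting $u$ off outside $B_2$ and enlarging $\Lambda$, we may assume that $u$ has compact support in $\R^n$, that $|u|+|Du|\le\Lambda$ everywhere, and that $\kappa\in\Q$ on $B_2$.

\subsection{The Hamiltonian}

Put $\alpha=r/(8\Lambda+8)$. For large constants $K,\beta,\gamma$ and $|x|\le2$, define
\[
q=-x\cdot p+\frac\alpha2|p|^2,\qquad\omega=e^{Kq},\qquad\Phi=\gamma\Bigl(\frac\omega K-\frac\beta2|x|^2\Bigr),\qquad H(x,p)=e^\Phi.
\]
For general $x$, replace $x$ in these formulas by a compactly supported smooth map that is the identity on $B_2$. Then $H_{pp}>0$, $H$ is superlinear in $p$, and $H$ is independent of $x$ for large $|x|$. The characteristics of $U_t=H(x,DU)$, and the Hessian along them, obey
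\begin{equation}\label{eq:char}
\dot\xi=-H_p,\qquad\dot p=H_x,\qquad\dot Z(e,e)=D^2H\bigl((e,Ze),(e,Ze)\bigr)\quad(e\in\R^n).
\end{equation}
The value of $H$ is constant along a characteristic. Let $\mathcal A=\{r/4\le|x|\le3/2,\ |p|\le\Lambda+1\}$.

\begin{flemma}\label{lem:ric}
If $K$ is large, $\beta$ is large given $K$, and $\gamma$ is large given $K$ and $\beta$, the following holds. Let $(\xi,p,Z)$ solve \eqref{eq:char} with $(\xi,p)\in\mathcal A$. Let $z(t)$ satisfy $|z|\le\Lambda+1$ and $|\dot z|\le H+\Lambda\max_t|H_p|$. Then
\[
\frac d{dt}F\bigl(\kappa(\xi,z,p,Z)\bigr)\ge H\qquad\text{whenever }|F|\le1.
\]
\end{flemma}

\begin{proof}
Here $c$, $C$ and $O(\cdot)$ do not depend on $K,\beta,\gamma$. Write $x=\xi(t)$ and $S_F=\sum_iF_i|\kappa_i|$. On $\mathcal A$ we have $e^{-CK}\le\omega\le e^{CK}$, and we take $\beta\ge K\max_{\mathcal A}\omega$. Then $|\dot\xi|+|\dot p|+|\dot z|\le C\gamma\beta H$. With $V_i=(e_i,Ze_i)$, formula \eqref{eq:var} gives
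\[
\frac{\dot F}{H}\ge\theta\sum_iF_i\bigl[(D\Phi\cdot V_i)^2+D^2\Phi(V_i,V_i)\bigr]-C\gamma\beta(1+S_F).
\]
Put $X_i=x\cdot e_i$ and $Y_i=(x-\alpha p)\cdot e^i$. By \eqref{eq:frame},
\begin{align*}
Dq\cdot V_i&=-\theta^{-1}\kappa_iY_i+O(1),\qquad D\Phi\cdot V_i=\gamma\,(\omega\,Dq\cdot V_i-\beta X_i),\\
D^2\Phi(V_i,V_i)&=\gamma\omega\bigl[K(Dq\cdot V_i)^2+\alpha|Ze_i|^2-2e_i\cdot Ze_i\bigr]-\gamma\beta|e_i|^2.
\end{align*}
Since $\alpha|p|\le|x|/2$, we have $\sum_iX_iY_i=x\cdot(x-\alpha p)\ge r^2/32$. So there is an index $j$ for which, after changing the sign of $e_j$ if necessary, $c\le X_j,Y_j\le C$. Therefore
\[
\frac{\dot F}H\ge cF_j(D\Phi\cdot V_j)^2+c\gamma\omega\Bigl(KF_j\kappa_j^2+\sum_iF_i\kappa_i^2\Bigr)-C\gamma\beta(1+S_F).
\]
Using $S_F^2\le\sum_iF_i\kappa_i^2$ and $\beta\ge\omega$, we obtain
\begin{equation}\label{eq:ric}
\frac{\dot F}H\ge c\gamma^2F_j\bigl(\beta X_j+\omega\theta^{-1}\kappa_jY_j+O(\omega)\bigr)^2+cK\gamma\omega F_j\kappa_j^2-C_*\frac{\gamma\beta^2}\omega,
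\end{equation}
where $C_*\ge1$ is independent of $K,\beta,\gamma$. There are two cases.

$\bullet$ Suppose $\omega\theta^{-1}\kappa_jY_j\le-\beta X_j/2$. Then $\kappa_j\le-c\beta/\omega$, and $F_j\ge c$ by Lemma~\ref{lem:Q}. The second term in \eqref{eq:ric} is at least $cK\gamma\beta^2/\omega$. This exceeds $2C_*\gamma\beta^2/\omega$ for $K$ large.

$\bullet$ Otherwise, for $\beta$ large, the bracket in the first term is at least $c(\beta+\omega\kappa_j^+)\ge c\omega(1+\kappa_j^+)$. By Lemma~\ref{lem:Q} the first term is at least $c\gamma^2\omega^2$. This exceeds $2C_*\gamma\beta^2/\omega$ for $\gamma$ large.

In both cases $\dot F/H\ge C_*\gamma\beta^2/\omega\ge1$.
\end{proof}

\subsection{The Deformed Graph}

We fix $K,\beta,\gamma$ as in Lemma~\ref{lem:ric}, with $\gamma\ge1$ and $\beta$ so large that
\begin{equation}\label{eq:a0}
H\le a_0:=\tfrac14e^{-\gamma\beta/32}\qquad\text{for }1/2\le|x|\le3/2,\ |p|\le\Lambda.
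\end{equation}
Since $\omega>0$, we have $H\ge4a_0$ for $|x|\le1/4$ and all $p$. Let $a_1=\min_{\mathcal A}H$.

\begin{proof}[Proof of Proposition~\ref{prop:path}]
Let $\mathfrak L(x,v)=\sup_p(-p\cdot v-H(x,p))$ and
\[
U(x,t)=\sup\Bigl\{u(\xi(0))-\int_0^t\mathfrak L(\xi,\dot\xi):\ \xi\text{ Lipschitz},\ \xi(t)=x\Bigr\},\qquad U=U(\cdot,s).
\]
By Tonelli's theory \cite[Chapter 6]{CS}, the supremum is attained, and every maximizer is a smooth characteristic with $p(0)=Du(\xi(0))$. We take $s_0\le1/a_1$ so small that on $[0,s_0]$ such characteristics satisfy $|p|\le\Lambda+1$ and move by less than $r/4$.

Translating a maximizer rigidly shows that $U$ is $C$-Lipschitz. The constant curve and the inequality $-Du\cdot\dot\xi-\mathfrak L\le H(\xi,Du(\xi))$ give
\[
s\inf_pH(x,p)\le U(x)-u(x)\le\int_0^sH\bigl(\xi,Du(\xi)\bigr)\,dt,
\]
where $\xi$ is a maximizer ending at $x$. With \eqref{eq:a0}, this yields $|U-u|\le Cs$ and the first two constraints.

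Let a smooth function $\phi$ touch $U$ from above at $y$, where $r/2\le|y|\le5/4$. Let $(\xi,p)$ be a maximizer ending at $y$; it stays in $\mathcal A$. Solve \eqref{eq:char} with $Z(0)=D^2u(\xi(0))$. Suppose $Z$ exists on $[0,t]$, where $t\le s$. Then the neighboring characteristics define a smooth function $\hat U_t$ near $\xi(t)$, with gradient $p(t)$ and Hessian $Z(t)$ at $\xi(t)$. These characteristics are competitors, so $\hat U_t\le U(\cdot,t)$, with equality at $\xi(t)$. Translating the arc $\xi|_{[t,s]}$ by a small vector $v$ gives
\[
\hat U_t(\xi(t)+v)\le\phi(y+v)+\int_t^s\mathfrak L(\xi+v,\dot\xi),
\]
with equality at $v=0$. Hence $Z(t)$ is bounded above independently of $t$. It is also bounded below, because $H_{pp}>0$ gives $\dot Z\ge-CI$. So $Z$ exists on $[0,s]$, and we put $\hat U=\hat U_s$.

Given $z$ with $|z-u(y)|\le a_1s$, let $z(t)$ be affine with $z(0)=u(\xi(0))$ and $z(s)=z$. Then $|\dot z|\le a_1+\Lambda\max_t|H_p|$, so Lemma~\ref{lem:ric} applies. We have $F\ge0$ at $t=0$, and $\dot F\ge a_1$ whenever $|F|\le1$. Hence $F\ge\min\{1,a_1s\}=a_1s$ at $t=s$. This is the cone constraint.
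\end{proof}

\section{A Priori Estimates}\label{sec:est}

Suppose that Theorem~\ref{thm:est} fails. Then there are solutions $u_k$, with right-hand sides $\psi_k$, and points $x_k\in B_{R/2}$ at which $\kappa_1\to\infty$. Along a subsequence, $x_k$ converges and $u_k$ converges locally uniformly to a Lipschitz function $u_\infty$.

We translate and dilate the coordinates about the limit of $(x_k,u_k(x_k))$, and enlarge $\Lambda$. We may then assume that the $u_k$ are defined on $B_4$, that $x_k\to0$, and that $\zeta=(|x|^2+z^2)/2$ satisfies $\bar\nabla^2\zeta\ge c\bar g$ on the graphs. We may also assume that $\bar g$ is Euclidean far away. By \eqref{eq:dom}, the curvatures of all the $u_k$ lie in $\Q$ for a fixed $\varepsilon>0$. In this section all constants are independent of $k$.

\subsection{The $C^1$ Estimates at Small Scales}

The next lemma adapts the gradient estimates of \cite{Ko,CW}. The use of such an estimate to obtain second order differentiability follows Shankar--Yuan \cite{SY}.

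\begin{flemma}\label{lem:grad}
Let $u=u_k$, $x_*\in B_2$, $0<r\le1$, and let $\ell$ be affine with $|D\ell|\le\Lambda$. Then
\[
|D(u-\ell)(x_*)|\le C\Bigl(r^{-1}\sup_{B_r(x_*)}|u-\ell|+r\Bigr).
\]
\end{flemma}

\begin{proof}
By \eqref{eq:var}, differentiating the equation gives $\mathcal L(\partial_au)=O(1+S)$ for each $a$, where
\[
\mathcal L=\theta\sum_i\nu_i\,(e_i\cdot D)^2+\mathbf b\cdot D,\qquad|\mathbf b|\le C(1+S),
\]
and the $e_i$ are frozen at the point. Put
\[
M=\sup_{B_r(x_*)}|u-\ell|+r^2,\quad w=u-\ell+2M,\quad t=|Dw|,\quad\chi=1-\frac{|x-x_*|^2}{r^2},\quad A=\frac{C_0}{Mr}.
\]
Then $M\le w\le3M$ and $t\le2\Lambda$. It suffices to show that $\chi t\le C_1M/r$ at a maximum point of $\chi t+Aw^2/2$ on $\overline{B_r(x_*)}$, for suitable $C_1\ge C_0\ge1$. Suppose not. Then the point is interior and $AMt\ge C_0C_1$. Let $\xi=Dw/t$, $Z=D^2u$, and $\Theta=AMt/\chi$. The first order condition is
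\[
Z\xi=Dt=-\frac t\chi\,(Aw\,\xi+D\chi),\qquad\text{so}\qquad|Z\xi|\le C\Theta.
\]
By \eqref{eq:frame} we can choose $j$, and the sign of $e_j$, with $\xi\cdot e_j\ge c$ and $\xi\cdot e^j\ge c$. Since $|D\chi|\le2AM/C_0$, for $C_0$ large we get
\[
\theta^{-1}\kappa_j\,\xi\cdot e^j\le-c\Theta+C<0.
\]
So $\nu_j\ge c$ by Lemma~\ref{lem:w}(b), and $\sum_i\nu_i(Dw\cdot e_i)^2\ge ct^2$.

Let $\mathcal T=\sum_i\nu_i(|Ze_i|^2-(\xi\cdot Ze_i)^2)\ge0$. Then $1+S\le C(\Theta+\sqrt{\mathcal T})$ and $\mathcal Lt\ge c\mathcal T/t-C(1+S)$. Since $m$ is bounded, $|\mathcal Lw|\le C+C(1+S)t$. At the maximum point,
\begin{align*}
0&\ge cAt^2+c\,\frac{\chi\mathcal T}t-C(1+S)AMt-C\Bigl(\frac\Theta r+\frac t{r^2}+AM\Bigr)\\
&\ge At^2\Bigl[c-C\Bigl(\frac{AM^2}\chi+\frac M{r\chi t}+\frac1{Ar^2t}+\frac M{t^2}\Bigr)\Bigr].
\end{align*}
The second line uses the Cauchy--Schwarz inequality and $t\le2\Lambda$. As $\chi t>C_1M/r$ and $M\ge r^2$, the last four terms add up to at most $(2\Lambda C_0+3)/C_1$. This is a contradiction for $C_1$ large.
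\end{proof}

\begin{flemma}\label{lem:seed}
There are $x_0\in B_{1/8}$ and a quadratic polynomial $Q$ such that $u_\infty=Q+o(|x-x_0|^2)$. The graph of $Q$ has $\kappa\in\Q$ at $x_0$.
\end{flemma}

\begin{proof}
Let $A=64\Lambda$. For $a\in\overline{B_{1/32}}$, the maximum of $u_k-A|x-a|^2/2$ is attained only in $\overline{B_{1/16}}$. Let $E_k$ be the set of all such maximum points, and define $E$ in the same way for $u_\infty$. On $E_k$ we have $D^2u_k\le AI$. Since $\sigma_1(\kappa)>0$, also $|D^2u_k|\le C$ there. The map $x\mapsto x-Du_k/A$ sends $E_k$ onto $\overline{B_{1/32}}$, so $|E_k|\ge c$. As $\limsup E_k\subset E$, we get $|E|>0$.

The infimum $W$ of the corresponding paraboloids above $u_\infty$ is semiconcave and equals $u_\infty$ on $E$. By Alexandrov's theorem, $W$ has a second order expansion $Q$ at some density point $x_0$ of $E$. Let $\ell$ be the affine part of $Q$ at $x_0$; then $|D\ell|\le\Lambda$. Put $\Omega(r)=\sup_{B_r(x_0)}|u_\infty-\ell|$.

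By Lemma~\ref{lem:grad}, $u_\infty-Q$ has Lipschitz constant at most $C(\Omega(4r)/r+r)$ on $B_{2r}(x_0)$. Every point of $B_r(x_0)$ is within distance $o(r)$ of $E$. Therefore
\[
\sup_{B_r(x_0)}|u_\infty-Q|\le o(1)\bigl(\Omega(4r)+r^2\bigr).
\]
In particular $\Omega(r)\le Cr^2+\Omega(4r)/32$ for small $r$. Iterating gives $\Omega(r)\le Cr^2$, and then $u_\infty-Q=o(r^2)$.

For $\delta>0$, a vertical translate of $Q+\delta|x-x_0|^2$ touches $u_k$ from above at a point that tends to $x_0$. Its curvature there lies in $\Q$. Since $\Q$ is closed, we conclude by letting $k\to\infty$ and then $\delta\to0$.
\end{proof}

We translate $x_0$ to the origin and keep the same function $\zeta$. For large $k$ we have $x_k\in B_{1/4}$.

\subsection{The Cutoff Function}

\begin{flemma}\label{lem:cut}
For large $k$ there is a continuous function $\eta\le C$ on the graph $\Sigma$ of $u_k$ over $\overline{B_1}$, with $\eta\ge1/C$ over $B_{1/4}$ and $\eta<0$ over $\partial B_1$. At each point over $B_1$, a smooth function $\hat\eta$ touches $\eta$ from below and satisfies there
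\[
|\nabla\hat\eta|\le C,\qquad L\hat\eta\ge-Cm-C\sum_i\nu_i\hat\eta_i^2.
\]
\end{flemma}

\begin{proof}
\emph{Step 1: the comparison function.} Put $Q_*=Q+\epsilon_1(r^2/2-|x|^2)$. Recall that $\Q$ lies in the open set $\Gamma_d$. So we can fix $\epsilon_1>0$, then $\delta>0$, and then $r<1/8$, such that
\[
\kappa\bigl(y,z,DQ_*(y),D^2Q_*\bigr)-\delta\one\in\Gamma_d\qquad\text{for }|y|\le r,\ |z-u_\infty(0)|\le(\Lambda+2)r,
\]
and $|u_\infty-Q|\le\epsilon_1r^2/16$ on $\overline{B_r}$.

Apply Proposition~\ref{prop:path} to $u_k$ with this $r$. We fix $s$ so small that $|U-u_\infty|\le\epsilon_1r^2/16$ on $\overline{B_r}$ for large $k$. Then $Q_*>U$ on $\overline{B_{r/2}}$ and $Q_*<U$ on $\partial B_r$. Define $v=\max\{U,Q_*\}$ on $B_r$ and $v=U$ elsewhere. This function is $C$-Lipschitz, and $v\ge U$.

At any $y\in B_{5/4}$, either $|y|<r$ and $v(y)=Q_*(y)$, or $|y|>r/2$ and $v(y)=U(y)$. Decreasing $\delta$, we conclude from the cone constraint:

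\smallskip
$(*)$ If a smooth function touches $v$ from above at $y\in B_{5/4}$, then a smooth $\hat v$ touches $v$ from below at $y$. If $|z-u_k(y)|\le\delta$, the vertical translate of the graph of $\hat v$ through $(y,z)$ has $\kappa-\delta\one\in\Gamma_d$ at that point.
\smallskip

\emph{Step 2: definition of $\eta$.} Put $w(y,z)=v(y)-z$. For a small constant $\tau>0$ and $X\in\Sigma$, define
\[
\eta(X)=\max_{Y\in\R^{n+1}}\Bigl\{w(Y)-\frac{\dist(X,Y)^2}{2\tau}\Bigr\}-2a_0s.
\]
Since $w$ is Lipschitz, a maximizer $Y=(y,z)$ has $\varrho:=\dist(X,Y)\le C\tau$. Moreover $0\le\eta(X)+2a_0s-w(X)\le C\tau$. For small $\tau$, the interior and boundary constraints give the stated bounds on $\eta$.

\emph{Step 3: the differential inequality.} The maximality of $Y$ shows that a smooth function touches $v$ from above at $y$. For small $\tau$, $(*)$ applies at $Y$. Let $\hat w(y',z')=\hat v(y')-z'$, and let $\Sigma'$ be the level set of $\hat w$ through $Y$, with upward normal $N'$ and second fundamental form $h'$.

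The function $\hat w-\dist(X,\cdot)^2/(2\tau)$ also has a local maximum at $Y$. Hence the geodesic from $Y$ to $X$ starts in the direction $N'$, and $\varrho=\tau|\bar\nabla\hat w|$ lies in $[\tau/C,C\tau]$. Let $T$ be its unit tangent at $X$, and put $T_i=\langle T,e_i\rangle$. Both $\langle N,\partial_z\rangle$ and $\langle T,\partial_z\rangle$ have positive lower bounds, so $|N+T|\ge c$. The reflected vectors
\[
\tilde e_i=e_i-2T_i\,\frac{N+T}{|N+T|^2}
\]
form an orthonormal basis of $T^\perp$, and $|\tilde e_i-e_i|\le C|T_i|$. Their parallel translates $e_i'$ form an orthonormal basis of $T_Y\Sigma'$.

For $X'=\exp^\Sigma_X(\sum t_ie_i)$, let $\hat\varrho(X')$ be the distance from $X'$ to $\exp^{\Sigma'}_Y(\sum t_ie_i')$. Since $w\ge w(Y)$ on $\Sigma'$ near $Y$, the smooth function
\[
\hat\eta=w(Y)-\frac{\hat\varrho^{\,2}}{2\tau}-2a_0s
\]
touches $\eta$ from below at $X$. The first variation of length gives $\hat\varrho_i=T_i$. The second variation, with the field that interpolates linearly between $e_i'$ and $e_i$ in a parallel frame, gives
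\[
\nabla_i\nabla_i\hat\varrho\le\frac{|\tilde e_i-e_i|^2}\varrho+C\varrho+\kappa_i\langle T,N\rangle-h'(e_i',e_i').
\]
By $(*)$ and Lemma~\ref{lem:w}(a), $\sum_i\nu_ih'(e_i',e_i')\ge\delta$. We fix $\tau$ so small that $C\varrho\le\delta$. Since $m>0$, it follows that
\[
L\hat\varrho\le m+\frac C\varrho\sum_i\nu_iT_i^2.
\]
Finally, $\hat\eta_i=-(\varrho/\tau)T_i$ and $L\hat\eta=-(\varrho/\tau)L\hat\varrho-\tau^{-1}\sum_i\nu_iT_i^2$. As $1/C\le\varrho/\tau\le C$ and $\tau$ is fixed, the lemma follows.
\end{proof}

\subsection{The $C^2$ Estimates}

The computation below follows the Pogorelov type estimate of Sheng--Urbas--Wang \cite{SUW}.

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Choose a constant $\theta_0>0$ with $\theta\ge2\theta_0$, and put $\varphi=-\log(\theta-\theta_0)$. On $\{\eta>0\}\subset\Sigma$ consider
\[
G=A\log\eta+\log\kappa_1+\varphi+B\zeta,
\]
where $B\ge1$ and then $A\ge1$ will be chosen large. By Lemma~\ref{lem:cut}, $G$ attains its maximum at a point over $B_1$. It suffices to bound $\eta\kappa_1$ there, so we assume $\kappa_1\ge1$.

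We replace $\eta$ by $\hat\eta$, still written $\eta$. We replace $\kappa_1$ by $h(e_1,e_1)$, with $e_1$ extended by radial parallel transport. The new function is smooth and has a local maximum at the same point. With $b_i=h_{11i}/\kappa_1$,
\begin{equation}\label{eq:crit}
A\,\eta_i/\eta+b_i+\varphi_i+B\zeta_i=0.
\end{equation}

Let $I=\{j:\nu_j>8\nu_1,\ \kappa_j\ge-\kappa_1/4\}$. For $j\in I$ we have $\kappa_j<\kappa_1$ and $2(\nu_j-\nu_1)/(\kappa_1-\kappa_j)\ge7\nu_j/(5\kappa_1)$. Also $\theta/(\theta-\theta_0)\ge1+c$. So Lemmas~\ref{lem:simons} and \ref{lem:cut} give $|\varphi_i|\le C(1+|\kappa_i|)$ and, for some $c_*>0$,
\begin{align*}
L\log h(e_1,e_1)&\ge m\kappa_1-\sum_i\nu_i\kappa_i^2-\sum_i\nu_ib_i^2+\frac65\sum_{j\in I}\nu_jb_j^2-C,\\
L\varphi&\ge(1+2c_*)\sum_i\nu_i\kappa_i^2+\sum_i\nu_i\varphi_i^2-C,\\
L\log\eta&\ge-C\,\frac m\eta-C\sum_i\nu_i\frac{\eta_i^2}{\eta^2},\qquad\qquad L\zeta\ge c-Cm.
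\end{align*}
We fix $B$ so that $cB$ exceeds the sum of the two additive constants by $1$. Then
\begin{align*}
0\ge{}&m\Bigl(\kappa_1-\frac{CA}\eta-CB\Bigr)+2c_*\sum_i\nu_i\kappa_i^2+1\\
&+\sum_i\nu_i\Bigl(\varphi_i^2-b_i^2-CA\frac{\eta_i^2}{\eta^2}\Bigr)+\frac65\sum_{j\in I}\nu_jb_j^2.
\end{align*}
Since $m>0$, either $\eta\kappa_1$ is bounded or the first term can be dropped. For $j\in I$, \eqref{eq:crit} gives, with $A$ fixed large,
\[
CA\frac{\eta_j^2}{\eta^2}=\frac CA(b_j+\varphi_j+B\zeta_j)^2\le\frac15b_j^2+c_*\kappa_j^2+1.
\]
For $j\notin I$, \eqref{eq:crit} gives, with a small fixed $\epsilon_2>0$,
\[
b_j^2+CA\frac{\eta_j^2}{\eta^2}\le(1+\epsilon_2)\varphi_j^2+\frac{C'}{\eta^2}\le\varphi_j^2+c_*\kappa_j^2+1+\frac{C'}{\eta^2}.
\]
Hence $c_*\sum_i\nu_i\kappa_i^2\le C'\eta^{-2}\sum_{j\notin I}\nu_j$. If $j\notin I$, then $\nu_j\le8\nu_1$ or $\kappa_j^2>\kappa_1^2/16$. In both cases $\nu_j\kappa_1^2\le16\sum_i\nu_i\kappa_i^2$. Therefore $\eta^2\kappa_1^2\le16nC'/c_*$.

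So $G$ is bounded above, and $\kappa_1\le C$ over $B_{1/4}$, independently of $k$. This contradicts $\kappa_1(x_k)\to\infty$.
\end{proof}

\begin{frmk}
Once $\kappa$ is bounded, it stays in a compact subset of $\Q\subset\Gamma_d$. Then \eqref{eq:f} is uniformly elliptic and concave in $D^2u$, and the Evans--Krylov and Schauder theories \cite{GT} give the higher order interior estimates.
\end{frmk}

\section{Existence of Solutions with Unbounded Curvature}\label{sec:ex}

In this section $\bar g$ is Euclidean and $P$ is strictly $\Upsilon$-stable. We apply the Cauchy--Kovalevskaya theorem after a Legendre transform, as Wang--Yuan \cite{WY} did for the special Lagrangian equation; see also \cite{QT}. The data will depend on a parameter $\delta$. Treating $\delta$ as an extra variable, we obtain solutions analytic in $\delta$ on a neighborhood independent of $\delta$.

Split $x=(x',y)$ with $x'\in\R^l$. If $w(\xi,y)$ satisfies $M:=D_\xi^2w>0$ on a product of balls, define $u$ by
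\[
u(D_\xi w,y)=\xi\cdot D_\xi w-w,\qquad\text{so that}\qquad Du=(\xi,-D_yw).
\]
The graphs of $Du$ and $Dw$ differ by a signed permutation of coordinates. Comparing the Pl\"ucker coordinates of their tangent planes, we see that $\det M$ times a $k\times k$ minor of $D^2u$ is, up to sign, a minor of $D^2w$ of size at least $l-k$. Also $\det M\det D^2u=\det(-D_y^2w)$. Each $\sigma_k(\kappa)$ is a combination of the $k\times k$ minors of $D^2u$ with coefficients analytic in $Du$. Therefore
\[
\mathcal E:=\det M\cdot P(\kappa)
\]
is a polynomial in $D^2w$ with coefficients analytic in $(\xi,D_yw)$. It makes sense even where $M$ degenerates. We write $W=\sqrt{1+|Du|^2}$.

By Theorem~\ref{thm:pos}(a), $\partial\Gamma_P$ is open and closed in $\{P=0\}$. So a connected solution is admissible once it is admissible at one point.

\subsection{When $c_{d-1}<0$}

\begin{flemma}\label{lem:mu}
There is $\mu\in\partial\Gamma_{P'}$ such that $\pi_a:=\partial_aP'(\mu)$ satisfy $\pi_a\ge0$ and $\sum_a\pi_a\mu_a<0$.
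\end{flemma}

\begin{proof}
Let $\mu$ have $d-2$ entries equal to $T$ and $n-d+1$ entries equal to $t$. Then
\[
P'(\mu)=T^{d-2}\bigl((n-d+1)t-c_{d-1}+O(1/T)\bigr),
\]
locally uniformly in $t$, with derivatives. If $T,t>r_1$, then $\mu\in\Gamma_{P'}$. For large $T$, decrease $t$ until $P'$ first vanishes. Then $\mu\in\partial\Gamma_{P'}$, so $\pi_a\ge0$, and $(n-d+1)t\to c_{d-1}$ as $T\to\infty$. Finally,
\[
\sum_a\pi_a\mu_a=(T\partial_T+t\partial_t)P'=T^{d-2}\bigl(c_{d-1}+o(1)\bigr)<0.\qedhere
\]
\end{proof}

\begin{fprop}\label{prop:ex1}
If $c_{d-1}<0$, the last assertion of Theorem~\ref{thm:class} holds.
\end{fprop}

\begin{proof}
Take $l=1$. On jets with $D_yw_\xi=0$, and with $\xi=0$ or $D_yw=0$, the shape operator is block diagonal. Explicitly,
\begin{align}
\mathcal E&=W^{-1}P'(\kappa')+w_{\xi\xi}\,P(\kappa',0)&&\text{if }\xi=0,\label{eq:E1}\\
\mathcal E&=W^{-3}P'(\kappa'')+w_{\xi\xi}\,P(\kappa'',0)&&\text{if }D_yw=0.\label{eq:E2}
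\end{align}
Here $\kappa'$ is the curvature of the graph of $-w(0,\cdot)$, and $\kappa''$ lists the eigenvalues of $-D_y^2w/W$.

Let $\mu$ be as in Lemma~\ref{lem:mu}. By Theorem~\ref{thm:pos}(a), $P_0:=-P(\mu,0)>0$. Consider the jet with $\xi=0$, $Dw=0$ and $D^2w=\operatorname{diag}(0,-\mu)$. There $\mathcal E=0$ and $\partial\mathcal E/\partial w_{\xi\xi}=-P_0\ne0$. So we can solve $\mathcal E=0$ with the Cauchy data
\[
-w(0,y)=\frac12\sum_a(\mu_a+\delta)y_a^2+Q_4(y),\qquad w_\xi(0,y)=0,
\]
where $Q_4$ is a quartic form. By uniqueness, $w$ is even under $\xi\mapsto-\xi$ and under $y\mapsto-y$.

First let $\delta=0$. The quadratic part of $P'(\kappa')$ is $\sum_a\pi_a\partial_a^2Q_4$ plus a form independent of $Q_4$. The nonzero operator $\sum_a\pi_a\partial_a^2$ maps quartic forms onto quadratic forms. Given a small $\epsilon>0$, we can therefore choose $Q_4$ so that \eqref{eq:E1} gives
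\[
w_{\xi\xi}(0,y)=\epsilon|y|^2+O(|y|^4).
\]
Along $y=0$, \eqref{eq:E2} applies, with $W=\sqrt{1+\xi^2}$. Differentiating it twice in $\xi$ at the origin gives
\[
P_0\,w_{\xi\xi\xi\xi}(0)=-\sum_a\pi_a(\mu_a+2\epsilon)>0.
\]

Next, \eqref{eq:E1} gives $\partial_\delta w_{\xi\xi}(0)=\sum_a\pi_a/P_0>0$ at $\delta=0$. Together with evenness, this shows that for small $\delta>0$, on a fixed neighborhood of the origin,
\[
c(\delta+\xi^2+|y|^2)\le w_{\xi\xi}\le C(\delta+\xi^2+|y|^2).
\]
Hence $u=u_\delta$ is an analytic solution on a fixed ball, bounded in $C^1$. At the origin its curvatures are $1/w_{\xi\xi}$ and $\mu+\delta\one\in\Gamma_{P'}$, so it is admissible by \eqref{eq:line}. The point $\xi=\sqrt\delta$, $y=0$ corresponds to $|x|\le C\delta^{3/2}$, while $|Du(x)-Du(0)|=\sqrt\delta$. So the $C^{1,\alpha}$ norm is unbounded near the origin for $\alpha>1/3$.
\end{proof}

\subsection{When $c_{d-1}=c_{d-2}=0$}

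\begin{fprop}\label{prop:ex2}
If $d\ge3$ and $c_{d-1}=c_{d-2}=0$, the last assertion of Theorem~\ref{thm:class} holds.
\end{fprop}

\begin{proof}
We look for $u$ depending only on $d$ variables $(x',y)\in\R^{d-1}\times\R$, and take $l=d-1$. Then $n-d$ of the curvatures vanish, and $\det M\cdot\sigma_d(\kappa)=-w_{yy}/W^{d+2}$. The other terms of $P$ have degree at most $d-3$. So they contribute to $\mathcal E$ only minors of $D^2w$ of size at least two. Near the zero jet, the equation $\mathcal E=0$ therefore takes the form
\[
w_{yy}=\mathcal G(\xi,w_y,M,D_\xi w_y),
\]
where $\mathcal G$ is analytic and vanishes to second order on $\{M=0,\ D_\xi w_y=0\}$. We solve it with the data
\[
w(\xi,0)=\delta|\xi|^2+|\xi|^4,\qquad w_y(\xi,0)=0.
\]
By uniqueness, $w$ is radial in $\xi$.

Give $\xi$, $\delta$ and $y$ the weights $1$, $2$ and $0$. We claim that every monomial in the Taylor series of $w$ has weight at least $4$. Suppose this holds for the coefficients of $y^0,\dots,y^{j+1}$. Then the coefficients of $y^0,\dots,y^j$ in $M$ and $D_\xi w_y$ have weight at least $2$. So the coefficient of $y^j$ in $\mathcal G$ has weight at least $4$, and hence so does that of $y^{j+2}$ in $w$. The claim follows by induction.

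Consequently $M=D_\xi^2(\delta|\xi|^2+|\xi|^4)+y^2\,O(\delta+|\xi|^2)$. For small $\delta>0$, on a fixed neighborhood of the origin,
\[
(\delta+|\xi|^2)I\le M\le C(\delta+|\xi|^2)I.
\]
As before, $u_\delta$ is an analytic solution on a fixed ball, bounded in $C^1$ and unbounded in $C^{1,\alpha}$ near the origin for $\alpha>1/3$. At the origin, $n-1$ of its curvatures form the vector $(2\delta)^{-1}(1,\dots,1,0,\dots,0)$, with $d-1$ ones. This is a large multiple of a vector of $\Gamma_{d-1}$, so it lies in $\Gamma_{P'}$. By \eqref{eq:line}, $u_\delta$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
We have $r_{d-1}=c_{d-1}/(n-d+1)$. If $c_{d-1}=0$, then $\binom{n-d+2}2r_{d-2}^2=c_{d-2}$. So in that case $c_{d-2}\ge0$, and $c_{d-2}>0$ when $d=2$, by strictness.

Thus (a) says that $r_{d-1}\ge0$ and $r_{d-2}>0$. Lemma~\ref{lem:gauge} and Theorem~\ref{thm:est} then give (b), and (b) contains (c). If (a) fails, then either $c_{d-1}<0$, or $d\ge3$ and $c_{d-1}=c_{d-2}=0$. Propositions~\ref{prop:ex1} and \ref{prop:ex2} give the last assertion, and so (c) fails.
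\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The functions $(\sigma_d/\sigma_{d-2})^{1/2}$ and $\sigma_d/\sigma_{d-1}$ satisfy \eqref{eq:dom}, the second by Newton's inequality. The case $d=2$ of the first is $\sigma_2^{1/2}$. So Theorem~\ref{thm:est} applies.

Suppose all $c_k\ge0$ and some $c_k>0$. By Descartes' rule of signs, each $r_k$ is nonnegative, and $\hat P^{(k)}<0$ on $(0,r_k)$. Hence $\hat P^{(k)}(r_{k+1})\le\hat P^{(k)}(0)\le0$, and at least one of these inequalities is strict when $k=0$. So $P$ is strictly $\Upsilon$-stable, and Theorem~\ref{thm:class} applies.
\end{proof}

\end{document}
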